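\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{rmk}[theorem]{\sc Remark}
\newtheorem{pgr}[theorem]{}
\newenvironment{remark}{\begin{rmk}\rm}{\end{rmk}}
\newenvironment{para}[1]{\begin{pgr}{\bf #1.}\rm\ }{\end{pgr}}
\newcommand\proof{\noindent{\em Proof.}\ \ }
\newcommand\qed{\hspace*{\fill}Q.E.D.\par\medskip}
\newcommand\PP{{\mathbb P}}
\newcommand\Af{{\mathbb A}}
\newcommand\FF{{\mathbb F}}
\newcommand\cA{{\cal A}}
\newcommand\cF{{\cal F}}
\newcommand\cG{{\cal G}}
\newcommand\cO{{\cal O}}
\newcommand\eps{\varepsilon}
\newcommand\tW{\widetilde W}
\newcommand\tV{\widetilde V}
\newcommand\td{\mathop{\rm td}\nolimits}

\begin{document}

\title{On curves of small span and the degree of twisted varieties}
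\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A projective variety of codimension $k$ is twisted if it meets every $k$-plane in a finite set. Lim, Nie, and Zeng showed that, for fixed $k$, the least degree of a twisted complete intersection in $\PP^n$ has order $n^{1+1/2+\cdots+1/k}$, and they asked whether other twisted varieties can have much smaller degree. We prove that they cannot. More generally, an $m$-dimensional variety of degree at most $c_r\,m^{1+1/2+\cdots+1/r}$ is covered by curves lying in $r$-planes, whatever its codimension, its singularities, and the characteristic. We also find the logarithm of the least degree of a twisted variety, up to an absolute constant factor, for all $k\le n/2$.

\medskip
\noindent 2020 {\em Mathematics Subject Classification}. Primary 14N05; Secondary 14M07, 14M10, 14N25.
\end{abstract}

\section*{Introduction}

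Let $V\subset\PP^n$ be a closed algebraic set of codimension $k$ over an algebraically closed field. It is called {\em $d$-twisted} if it has finite intersection with every $k$-dimensional variety of degree at most $d$. For $d=1$ this says that no curve on $V$ lies in a $k$-plane. Such varieties were introduced by Dvir and Lovett \cite{DL} to construct subspace evasive sets, and by Blagojevi\'c, Bukh, and Karasev \cite{BBK} for Tur\'an problems. Dvir, Koll\'ar, and Lovett \cite{DKL} treated arbitrary $d$. The degree of $V$ controls the size of the finite intersections, so one wants to know how small it can be.

Put $\sigma_k=1+\frac12+\cdots+\frac1k$. For fixed $d$ and $k$, Lim, Nie, and Zeng \cite[Theorem 1.2]{LNZ} found $d$-twisted complete intersections of degree $O(n^{\sigma_k})$. Using the existence of linear subspaces on complete intersections \cite{DM}, they proved that this order is optimal among complete intersections. They posed the problem of whether twisted varieties which are not complete intersections can have much smaller degree. For arbitrary varieties of fixed codimension, we know of no earlier lower bound growing faster than linearly in $n$.

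We settle this problem by proving the following, which is Theorem (\ref{Main}).
\begin{quote}\em
For each $r\ge1$ there is a constant $c_r>0$ such that every point of a projective variety $V$ of dimension $m$ and degree at most $c_r m^{\sigma_r}$ lies on a curve of $V$ contained in an $r$-plane.
\end{quote}
For example, degree at most $c_2m^{3/2}$ forces $V$ to be covered by plane curves. The exponent is optimal for every $r$.

For a complete intersection, the argument of \cite{LNZ} discards the $i-1$ equations of largest degree, for a suitable $i$, and finds an $i$-plane in the zero set $W$ of the others. This plane meets $V$ in a curve. We keep this outline. In general there is no such list of equations, so we have to construct $W$, and then find linear subspaces on it from its degree and sectional genus alone.

In \S\ref{Background} we fix our conventions and collect estimates for canonical degrees and Hilbert functions.

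In \S\ref{Linear} we show that a variety is covered by $r$-planes when its dimension is large compared with the $r$-th power of the ratio of its sectional genus to its degree. The step from lines to $r$-planes is Lemma (\ref{Grid}).

In \S\ref{Lifting} we construct $W$ from a gap in the degrees of the equations of a curve section of $V$. The constants do not depend on $\dim V$.

In \S\ref{Span} we prove the main theorem.

In \S\ref{Twisted} we deduce the bound for twisted varieties. We then let the codimension grow, and show that for $d=1$ and all $k\le n/2$ complete intersections are optimal up to a fixed power.

The partial degrees used in \S\ref{Lifting}, and the converse of B\'ezout's theorem which they satisfy, are taken from Walsh \cite{Walsh}, who refined work of Chardin and Philippon \cite{CP}. For earlier results on lifting varieties from a general linear section, see Laudal \cite{Laudal} and Chiantini and Ciliberto \cite{CC}.

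\section{Background material}\label{Background}

We work over an algebraically closed field $\FF$ of arbitrary characteristic. Varieties are reduced and irreducible, and intersections carry their reduced structure unless we say otherwise.

\begin{para}{Notation}
An {\em $r$-plane} is an $r$-dimensional linear subspace. For a projective variety $W\subset\PP^n$ of positive dimension we write:
\begin{itemize}
\item[] $\nu:\tW\to W$ for the normalization, and $L=\nu^*\cO(1)$;
\item[] $g(W)$ for the arithmetic genus of a generic curve section of $W$;
\item[] $\lambda(W)=2+\lceil 2g(W)/\deg W\rceil$.
\end{itemize}
A morphism $\varphi:\PP^r\to\tW$ is {\em linear} if $\varphi^*L\cong\cO(1)$. The Hilbert function of a closed set $T\subset\PP^n$ is denoted by $h_T$. Logarithms are natural.
\end{para}

\begin{para}{Generic choices}\label{Generic}
Our existence statements can be checked after extending $\FF$, so we assume that $\FF$ is uncountable. By a {\em field of definition} we mean a countable algebraically closed subfield $K$ over which the objects in question are defined. A point of a variety defined over $K$ is {\em generic} over $K$ if it lies in no proper closed subset defined over $K$. Any two generic points are conjugate under ${\rm Aut}(\FF/K)$. When $K$ is not named, it is a field of definition for everything chosen so far.

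Let $Y$ be a projective variety and $\Lambda$ a generic linear subspace. The following facts are standard (see \cite{Jouanolou} for Bertini's theorems).
\begin{enumerate}
\item[a)] The intersection $Y\cap\Lambda$ is proper and generically transverse. If it has positive dimension, it is irreducible and has the same degree and the same $\lambda$ as $Y$.
\item[b)] If $Y\cap\Lambda$ is nonempty and lies in a closed set $Z$ defined over $K$, then $Y\subset Z$.
\item[c)] A generic projection $Y\to\PP^q$ is finite and separable if $q=\dim Y$. It is finite and birational onto its image if $q>\dim Y$.
\end{enumerate}
\end{para}

\begin{para}{Rational curves}\label{MM}
We use the following theorem of Miyaoka and Mori (\cite{MiMo}, \cite[II.5.8]{Kollar}), valid in every characteristic. Let $X$ be a projective variety, $L$ an ample line bundle, and $B$ an irreducible complete curve in the smooth locus of $X$ with $K_X\cdot B<0$. Then each point of $B$ lies on a rational curve $\Gamma\subset X$ with
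$$L\cdot\Gamma\le 2\dim X\,\frac{L\cdot B}{-K_X\cdot B}.$$
\end{para}

\begin{lemma}\label{Canonical}
Let $W$ be a projective variety of dimension $m\ge1$ and degree $\delta$, and let $\lambda=\lambda(W)$.
\begin{enumerate}
\item[{\rm a)}] The preimage $B\subset\tW$ of a generic curve section is an integral curve in the smooth locus, and $-K_{\tW}\cdot B>(m+1-\lambda)\delta$.
\item[{\rm b)}] The singular locus of $\tW$ lies in the support of an effective divisor $R$ with $R\cdot L^{m-1}<\lambda\delta$.
\end{enumerate}
\end{lemma}
\proof The singular locus of $\tW$ has codimension at least two, so $B$ misses it. With its scheme structure, $B$ is cut out by $m-1$ sections of $L$. It is irreducible and generically reduced, hence integral. It maps finitely and birationally to the curve section, so $p_a(B)\le g(W)$. Adjunction gives
$$(K_{\tW}+(m-1)L)\cdot B\le 2g(W)-2<(\lambda-2)\delta,$$
which is a).

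Let $R$ be the ramification divisor of a generic projection $\tW\to\PP^m$. It is linearly equivalent to $K_{\tW}+(m+1)L$, so $R\cdot L^{m-1}<\lambda\delta$. By purity of the branch locus \cite[X.3.1]{SGA}, the projection is \'etale outside $R$. Hence $\tW$ is smooth there.\qed

Part a) of the next lemma is due to Chardin \cite{Chardin}, and part b) is a weak form of a bound of Chardin and Philippon \cite{CP}. We give proofs, the second using the B\'ezoutian as in \cite{SS}.

\begin{lemma}\label{Hilbert}
Let $M\ge2$, and let $T$ be a closed set of pure dimension $q$ and degree $\delta$ in a projective space of dimension at most $M$.
\begin{enumerate}
\item[{\rm a)}] If $T$ is irreducible, then $h_T(t)\le\delta\binom{t+q}{q}$ for all $t\ge0$.
\item[{\rm b)}] If $T$ is a union of irreducible components of the zero set of some forms of degree $e$, then $h_T(t)\ge\delta\binom{t-Me+q}{q}$ for all $t\ge Me$.
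\item[{\rm c)}] If $T$ is irreducible and as in {\rm b)}, with $q,e\ge1$, then $\lambda(T)\le3Me$.
\end{enumerate}
\end{lemma}
\proof a) Take a generic projection $T\to\PP^q$ and a generic point $p\in\PP^q$. Suppose a form of degree $t$ vanishes on $T$ to order $t+1$ at the $\delta$ points over $p$. Its norm is a form of degree $\delta t$ vanishing to order $\delta(t+1)$ at $p$. So the norm is zero, and the form vanishes on $T$. The bound follows by counting the conditions imposed.

b) First let $q=0$. Work in an affine chart $\Af^j\supset T$, where $1\le j\le M$; the case $j=0$ is trivial. The points of $T$ are isolated zeros of $j$ general linear combinations $f_1,\ldots,f_j$ of the given equations. Write
$$f_i(x)-f_i(y)=\sum_l g_{il}(x,y)(x_l-y_l),\qquad \deg g_{il}<e,$$
and put $\Delta=\det(g_{il})$. Fix $p\in T$ and let $A=\cO_p/(f_1,\ldots,f_j)$. For $\theta$ in the dual module $A^*$, let $\beta(\theta)\in\FF[x]$ be obtained by applying $\theta$ to $\Delta$ in the variables $y$. Then $\deg\beta(\theta)\le Me$. By Cramer's rule, $(x_l-y_l)\Delta$ lies in the ideal of the $f_i(x)-f_i(y)$. Therefore
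$$u\,\beta(\theta)\equiv\beta(u\theta)\pmod{f_1,\ldots,f_j}\qquad\mbox{for all }u\in\FF[x].$$
Taking for $u$ high powers of polynomials vanishing at $p$, we see that $\beta(\theta)$ vanishes on $T\setminus\{p\}$.

Also $\beta$ induces an $A$-linear map $A^*\to A$. The socle of $A^*$ is spanned by evaluation at $p$. Its image $\Delta(x,p)$ generates the socle of $A$, by Wiebe's lemma \cite[\S2.3]{BH}. So the map is injective, hence bijective, and some $\beta(\theta)$ is nonzero at $p$. Thus $h_T(t)=\delta$ for $t\ge Me$.

For $q>0$, a generic hyperplane section $T'$ satisfies the same hypothesis, and $h_T(t)-h_T(t-1)\ge h_{T'}(t)$. Summing from $Me$ to $t$ gives b) by induction on $q$.

c) Apply b) to a generic curve section. For large $t$ we get $\delta t+1-g(T)\ge\delta(t-Me+1)$. Hence $g(T)\le\delta Me$ and $\lambda(T)\le2+2Me\le3Me$.\qed

\section{Linear subspaces on varieties of small sectional genus}\label{Linear}

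We first show that a large family of lines produces linear subspaces of higher dimension. The proof imitates the usual proof that a polynomial vanishing on a large grid is zero, with the codimension of the family in the role of the degree.

Let $X\subset\Af^n$ be a closed set. Let $\cA_r\cong\Af^{(r+1)n}$ be the space of affine linear maps $\Af^r\to\Af^n$, not necessarily injective. Let $\cF_r\subset\cA_r$ be the closed set of maps with image in $X$.

\begin{lemma}\label{Grid}
Let $\cF$ be an irreducible component of $\cF_1$, of codimension $c\ge1$ in $\cA_1$. For general $f\in\cF$ and every $r\ge1$, the map
$$\varphi_f(u_1,\ldots,u_r)=f(u_1+\cdots+u_r)$$
lies in an irreducible closed subset of $\cF_r$ of codimension at most $c^r$ in $\cA_r$.
\end{lemma}
\proof For a finite set $B\subset\Af^1$ put $G(B)=\{f\in\cA_1: f(B)\subset X\}$. We claim that for $0\le s\le c$ there is a set $B_s$ of $s$ points such that every component of $G(B_s)$ containing $\cF$ has codimension at least $s$.

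Take $B_0=\emptyset$, and suppose that $B_s$ has been found, with $s<c$. A component $G$ of $G(B_s)$ which strictly contains $\cF$ is not contained in $\cF_1$. Hence $G\not\subset G(\{b\})$ for all but finitely many $b$. Choose $b\notin B_s$ which works for all such $G$, and put $B_{s+1}=B_s\cup\{b\}$. A component of $G(B_{s+1})$ containing $\cF$ is either $\cF$ or a proper closed subset of one of these $G$. This proves the claim.

With $B=B_c$, it follows that $\cF$ is a component of $G(B)$. Let $f\in\cF$ lie on no other component of $G(B)$.

For each $b\in B^{r-1}$, impose on $\varphi\in\cA_r$ the condition that $u\mapsto\varphi(u,b)$ belongs to $\cF$. Each of these $c^{r-1}$ conditions defines a subvariety of codimension $c$, namely the preimage of $\cF$ under a surjective linear map. The connected group of translations of $\Af^1$ preserves $\cF$, so $\varphi_f$ satisfies all the conditions. Let $\cG$ be a component of the resulting intersection which contains $\varphi_f$. Its codimension is at most $c^r$.

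We show by induction on $s$ that
$$\varphi(\Af^s\times B^{r-s})\subset X\qquad\mbox{for all }\varphi\in\cG.$$
For $s=1$ this holds by construction. Assume it for some $s<r$, and fix $b\in B^{r-s-1}$. Consider the morphism
$$\cG\times\Af^s\to\cA_1,\qquad(\varphi,a)\mapsto\bigl(u\mapsto\varphi(a,u,b)\bigr).$$
Its image is irreducible, and lies in $G(B)$ by the inductive hypothesis. The image contains $f$: take $\varphi=\varphi_f$, and choose $a$ so that the coordinates of $a$ and $b$ add up to zero. By the choice of $f$, the image lies in $\cF$. This is the assertion for $s+1$. The case $s=r$ gives $\cG\subset\cF_r$.\qed

The lines to which we apply the lemma come from (\ref{MM}).

\begin{proposition}\label{Lines}
Let $W\subset\PP^n$ be a variety of dimension $m\ge6\lambda$, where $\lambda=\lambda(W)$. For every $x\in W$, the lines of $W$ through $x$ form a nonempty family of dimension at least $m-6\lambda$.
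\end{proposition}
\proof For $1\le s\le m$ let $I_s$ be the irreducible variety of pairs $(x,\Lambda)$, where $\Lambda$ is a linear subspace of codimension $m-s$ and $x\in W\cap\Lambda$. For a generic pair, $W\cap\Lambda$ is an $s$-dimensional variety with the same $\lambda$, and $x$ lies on a generic curve section of it.

Take $s=3\lambda$, and apply (\ref{MM}) and Lemma (\ref{Canonical}) to the normalization of $W\cap\Lambda$. We find a curve through $x$ of degree less than $6\lambda/(2\lambda+1)<3$. Thus $W\cap\Lambda$ contains the support of a plane conic through $x$, where double lines are allowed. This is a closed condition, so it holds for all pairs in $I_{3\lambda}$.

Suppose that some $x\in W$ lies on no line of $W$. Then the conics through $x$ supported on $W$ form a complete family $Q$ of smooth conics. Among the subspaces of codimension $b=m-3\lambda$ through $x$, those containing a given plane through $x$ form a set of codimension $2b$. Every such subspace contains a member of $Q$, so $\dim Q\ge2b\ge m$. The total space of $Q$ has dimension greater than $m$, so some $y\ne x$ lies on a complete one-dimensional subfamily. Normalizing the base gives a ruled surface, mapping generically finitely to $W$, with two disjoint sections contracted to $x$ and $y$. Both sections have negative self-intersection. This is impossible, since disjoint sections of a ruled surface have opposite self-intersections. Hence every point of $W$ lies on a line.

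Now apply this conclusion to the generic sections of $W$ of dimension $6\lambda$. By closedness again, for every $(x,\Lambda)\in I_{6\lambda}$ there is a line through $x$ in $W\cap\Lambda$. So the lines of $W$ through $x$ form a closed subset of $\PP^{n-1}$ which meets every linear subspace of codimension $m-6\lambda$.\qed

\begin{theorem}\label{Planes}
Let $W$ be a projective variety of dimension $m$, and let $r\ge1$. If
$$m\ge(6\lambda(W)+1)^r+r,$$
then every point of $\tW$ is in the image of a linear morphism $\PP^r\to\tW$. In particular $W$ is covered by $r$-planes.
\end{theorem}
\proof Let $\lambda=\lambda(W)$. Project $W$ generically onto a hypersurface $\overline X\subset\PP^{m+1}$, and let $X$ be its part in a generic affine chart. Then $\tW$ is the normalization of $\overline X$. By Proposition (\ref{Lines}), the lines through a general point of $X$ form a family of dimension at least $m-6\lambda$. Counting the base point and the scaling of the parameter, we get a component $\cF$ of $\cF_1$ of dimension at least $2m-6\lambda+1$ on which $f\mapsto f(0)$ dominates $X$. Since $\dim\cA_1=2m+2$, its codimension $c$ is at most $6\lambda+1$.

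By Lemma (\ref{Grid}), for general $x\in X$ the maps $\varphi\in\cF_r$ with $\varphi(0)=x$ form a set of codimension at most $c^r$ in the space of $(m+1)\times r$ matrices. The matrices of rank less than $r$ have codimension $m+2-r>c^r$. Hence $x$ lies on an $r$-plane of $\overline X$.

There is therefore a $\PP^r$-bundle $P$ over a normal projective variety, with a surjective morphism $P\to\overline X$ which embeds each fiber as an $r$-plane. Since $P$ is normal, this morphism factors through a surjection $P\to\tW$.\qed

\begin{remark}
The exponent $r$ cannot be lowered. A general hypersurface of degree $d\ge2$ in $\PP^{m+1}$ has $\lambda=d$. By a dimension count it contains no $r$-plane when $\binom{d+r}{r}>(r+1)(m+1-r)$.
\end{remark}

\section{Partial degrees and lifting}\label{Lifting}

In this section we fix an integer $M\ge2$ and put
$$C=(2M)^{2M^2}.$$

\begin{para}{Partial degrees}\label{Partial}
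(Compare \cite[\S2]{Walsh}, where they are numbered in the opposite order.) Let $Y$ be a variety of dimension $s\ge1$ and codimension $k\ge1$ in a projective space of dimension at most $M$. For $e\ge0$ let $Z_e(Y)$ be the common zero set of the forms of degree $e$ vanishing on $Y$. These sets decrease from the whole space to $Y$. Let $s+z_Y(e)$ be the largest dimension of a component of $Z_e(Y)$ containing $Y$. Define
$$e_a=e_a(Y)=\min\{e\ge0: z_Y(e)<a\},\qquad 1\le a\le k+1.$$
Then $e_1\ge\cdots\ge e_k>e_{k+1}=0$. We put $P_a=e_{a+1}\cdots e_k$ for $0\le a\le k$, so that $P_k=1$.

If $e_{a+1}\le e<e_a$, then $z_Y(e)=a$. In this case every $(s+a)$-dimensional component of $Z_e(Y)$ containing $Y$ is also a component of $Z_{e_{a+1}}(Y)$.
\end{para}

Parts a) and b) below are a form of Walsh's converse to B\'ezout's theorem \cite[Theorem 1.3]{Walsh}. As in his work, the proof compares Hilbert functions.

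\begin{lemma}\label{Degrees}
Let $Y$ be as in {\rm (\ref{Partial})}.
\begin{enumerate}
\item[{\rm a)}] For $0\le a\le k$, an $(s+a)$-dimensional component of $Z_{e_{a+1}}(Y)$ containing $Y$ has degree at most $P_a$. In particular $\deg Y\le P_0$.
\item[{\rm b)}] For $0\le a\le k$, every variety $T\supset Y$ of dimension $s+a$ has degree at least $P_a/C$. In particular $P_0\le C\deg Y$.
\item[{\rm c)}] Let $1\le a<k$, and let $e$ be an integer with
\begin{equation}\label{Range}
Ce_{a+1}\le e<e_a.
\end{equation}
Then $Z_e(Y)$ has exactly one $(s+a)$-dimensional component containing $Y$, and it does not depend on $e$.
\end{enumerate}
\end{lemma}
\proof a) No $(s+b)$-dimensional variety containing $Y$ lies in $Z_{e_b}(Y)$. So we can choose in turn forms $f_k,\ldots,f_1$ of degrees $e_k,\ldots,e_1$, vanishing on $Y$, such that for each $b$ all components of $\{f_k=\cdots=f_{b+1}=0\}$ containing $Y$ have dimension $s+b$. The variety in the statement is one of these components for $b=a$. B\'ezout's inequality bounds its degree.

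b) We prove $\deg T\ge(2M)^{-2M(k-a)}P_a$ by descending induction on $a$. The case $a=k$ is clear. For $a<k$, let $b\le k$ be the least index greater than $a$ with $e_b>2Me_{b+1}$. It exists because $e_{k+1}=0$. By the minimality of $b$,
$$P_a\le(2M)^{M(b-a)}\,e_b^{\,b-a}P_b .$$
Put $t=e_b-1\ge2Me_{b+1}$, and let $S\supset Y$ be an $(s+b)$-dimensional component of $Z_t(Y)$. A form of degree $t$ vanishing on $T$ vanishes on $Y$, and hence on $S$. Thus $h_S(t)\le h_T(t)$. Since $S$ is a component of $Z_{e_{b+1}}(Y)$, Lemma (\ref{Hilbert}) gives
$$\deg S\;\frac{(e_b/2)^{s+b}}{(s+b)!}\ \le\ h_S(t)\ \le\ h_T(t)\ \le\ e_b^{\,s+a}\deg T .$$
So $\deg T\ge(2M)^{-M}e_b^{\,b-a}\deg S$. The inductive hypothesis for $S$ now gives the required bound.

c) Suppose that $S_1\ne S_2$ are two such components, with $\deg S_1\le\deg S_2$, and put $q=s+a$. A form of degree $e$ vanishing on $S_1$ vanishes on $Y$, and hence on $S_2$. So $h_{S_1\cup S_2}(e)=h_{S_1}(e)$. Both varieties are components of $Z_{e_{a+1}}(Y)$, and Lemma (\ref{Hilbert}) yields
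$$\frac12\ \ge\ \binom{e-Me_{a+1}+q}{q}\Big/\binom{e+q}{q}\ \ge\ 1-\frac{qMe_{a+1}}{e}\ \ge\ 1-\frac{M^2}{C}.$$
This is absurd. The unique component is independent of $e$ because the sets $Z_e(Y)$ decrease.\qed

We denote the component in c) by $S_a(Y)$. It is defined over every field of definition of $Y$. It behaves well under generic sections and projections.

\begin{lemma}\label{Compare}
Let $Y'$ and $Y$ be as in {\rm (\ref{Partial})}, with $Y$ of codimension $k$, and let $1\le a\le k$.
\begin{enumerate}
\item[{\rm a)}] If $Y=Y'\cap\Lambda\subset\Lambda$ is a generic linear section, then $e_a(Y)\le e_a(Y')\le Ce_a(Y)$.
\item[{\rm b)}] If $Y=\pi(Y')$ is the projection from a generic point, then $e_a(Y')\le e_a(Y)$.
\end{enumerate}
Suppose in addition that $a<k$ and that one integer $e$ satisfies {\rm (\ref{Range})} for both $Y$ and $Y'$. Then $S_a(Y)=S_a(Y')\cap\Lambda$ in case {\rm a)}, and $S_a(Y)=\pi(S_a(Y'))$ in case {\rm b)}.
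\end{lemma}
\proof In case a), restricting forms gives $Z_e(Y)\subset Z_e(Y')\cap\Lambda$ for all $e$. So a component $Z\supset Y$ of $Z_e(Y)$ lies in $Z'\cap\Lambda$ for some component $Z'$ of $Z_e(Y')$. By (\ref{Generic}), $Z'$ contains $Y'$, and $Z'\cap\Lambda$ is irreducible of the expected dimension. Hence $z_Y(e)\le z_{Y'}(e)$, and $e_a(Y)\le e_a(Y')$ for every $a$. By Lemma (\ref{Degrees}),
$$\prod_a e_a(Y')\le C\deg Y'=C\deg Y\le C\prod_a e_a(Y),$$
which gives the other inequality. Under the additional hypothesis take $Z=S_a(Y)$. Comparing dimensions, we find $Z'=S_a(Y')$ and $Z=Z'\cap\Lambda$.

In case b), pulling back forms shows that a component $Z'\supset Y'$ of $Z_e(Y')$ projects into $Z_e(Y)$. Its image has dimension $\dim Z'$, unless $Z'$ is the whole space. Hence $z_Y(e)\ge\min\{z_{Y'}(e),k\}$, which gives the inequality. The last assertion follows by taking $Z'=S_a(Y')$.\qed

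Now let $V\subset\PP^n$ be a variety of positive dimension and codimension $k\ge1$, where $n$ may be much larger than $M$. We put
$$\eps_a(V)=e_a(V\cap\Lambda),$$
where $\Lambda$ is a generic $(k+1)$-plane, regarded as the ambient space of the curve $V\cap\Lambda$. By conjugacy this does not depend on $\Lambda$.

\begin{proposition}\label{Lift}
Let $V\subset\PP^n$ have dimension $m$, codimension $k$, and field of definition $K$. Assume that $m\ge k+2$ and $2k+2\le M$. Suppose that $\eps_a(V)>C^2\eps_{a+1}(V)$ for some $1\le a<k$. Then there is a variety $W\supset V$ of dimension $m+a$, defined over $K$, such that:
\begin{enumerate}
\item[{\rm a)}] $W\cap\Lambda=S_a(V\cap\Lambda)$ for every $(k+1)$-plane $\Lambda$ generic over $K$;
\item[{\rm b)}] $\lambda(W)\le3M\eps_{a+1}(V)$;
\item[{\rm c)}] $V$ is not contained in the image of the singular locus of $\tW$.
\end{enumerate}
\end{proposition}
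\proof Write $\eps_b=\eps_b(V)$, $\mu=k+1$, and $j=k-a$. Let $\Pi$ be a $2\mu$-plane generic over $K$, and $\Lambda$ a generic $\mu$-plane in $\Pi$. By Lemma (\ref{Compare}), the integer $e=C^2\eps_{a+1}$ satisfies (\ref{Range}) for both $V\cap\Pi$ and $V\cap\Lambda$. So $S_\Pi=S_a(V\cap\Pi)$ and $S_\Lambda=S_a(V\cap\Lambda)$ are defined. They have codimension $j$ in $\Pi$ and $\Lambda$ respectively, and $S_\Lambda=S_\Pi\cap\Lambda$.

Consider the irreducible variety of triples $(p,\Lambda_1,\Lambda_2)$, where $p\in S_\Pi$ and the $\Lambda_i$ are $\mu$-planes of $\Pi$ through $p$. It has dimension $2\mu-j+2\mu^2$. Choose a triple generic over the algebraic closure of $K(\Pi)$, and write $\td$ for transcendence degree over $K$. Since $\Lambda_1$ and $\Lambda_2$ span $\Pi$,
$$\td(p,\Lambda_1,\Lambda_2)=(2\mu+1)(n-2\mu)+2\mu-j+2\mu^2=2\mu(n-\mu)+n-j.$$
Every $\mu$-plane of $\Pi$ meets $S_\Pi$, so each $\Lambda_i$ is generic in $\Pi$. Hence $p\in S_{\Lambda_i}$. This variety is defined over the algebraic closure of $K(\Lambda_i)$, and so
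$$\td(p,\Lambda_i)\le(\mu+1)(n-\mu)+\mu-j=\mu(n-\mu)+n-j .$$
It follows that
$$\td(p)\le\td(p,\Lambda_1)+\td(p,\Lambda_2)-\td(p,\Lambda_1,\Lambda_2)\le n-j.$$

Let $W$ be the smallest closed set defined over $K$ which contains $p$. It is a variety of dimension at most $n-j=m+a$. It contains $S_\Pi$, because $p$ is generic on $S_\Pi$. By (\ref{Generic}) we get $\dim W=m+a$ and $W\cap\Pi=S_\Pi$. Since $W\supset V\cap\Pi$, we also get $W\supset V$. Assertion a) holds for $\Lambda=\Lambda_1$, and hence for all generic $\Lambda$ by conjugacy.

The variety $W\cap\Lambda$ is a component of $Z_{\eps_{a+1}}(V\cap\Lambda)$. So b) follows from Lemma (\ref{Hilbert}). By Lemma (\ref{Degrees}) we also have $\deg W\le P_a=\eps_{a+1}\cdots\eps_k$.

If c) fails, then by Lemma (\ref{Canonical}) there is a variety $T\supset V$ of dimension $m+a-1$ and degree less than $3M\eps_{a+1}P_a$. Cutting by a generic $\mu$-plane and applying Lemma (\ref{Degrees}), we get
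$$\deg T\ge P_{a-1}/C=\eps_aP_a/C>C\eps_{a+1}P_a.$$
This is a contradiction, since $C\ge3M$.\qed

\section{Curves of small span}\label{Span}

We now combine the two preceding sections. The constants of \S\ref{Lifting} depend on the codimension, so we apply Proposition (\ref{Lift}) to projections of $V$ and then return to the original space.

\begin{theorem}\label{Main}
There is an absolute constant $\gamma$ with the following property. Let $r\ge1$ and $c_r=\exp(-\gamma r^{12})$. Let $V\subset\PP^N$ be a variety of dimension $m$ and degree
$$D\le c_r\,m^{\sigma_r}.$$
Then every point of $V$ lies on an irreducible curve in $V$ whose linear span has dimension at most $r$.
\end{theorem}
\proof Put
$$M=8r^3,\qquad C=(2M)^{2M^2},\qquad A=C^{7r^3},\qquad t=D^{1/\sigma_r}\ge1.$$
Since $\log C=O(r^7)$, we can choose $\gamma$ so that $c_r\le(20MA)^{-r^2}$ for all $r$. As $\sigma_r\le r$, the hypothesis gives
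\begin{equation}\label{Large}
m\ge(20MA)^r\,t.
\end{equation}

\medskip
\noindent{\em Step 1. Choice of a projection.}
Enlarging the ambient space, assume that $N\ge m+M$. Let $K$ be a field of definition of $V$, and $U=H^0(\PP^N,\cO(1))$. Take a generic flag of subspaces $U_k\subset U$, with $\dim U_k=m+k+1$, for $r\le k\le r+2r^3$. Let $V_k\subset\PP^{m+k}$ be the image of $V$ under the projection given by $U_k$. The map $V\to V_k$ is finite and birational. The variety $V_k$ has degree $D$ and is defined over the algebraic closure $K_k$ of $K(U_k)$. Throughout this range $2k+2\le M$ and $m\ge k+2$.

We use the genericity of the flag in both directions:
\begin{itemize}
\item $U_k$ is a hyperplane of $U_{k+1}$ generic over $K_{k+1}$, so $V_k=\pi(V_{k+1})$ is the projection from a point $o$ generic over $K_{k+1}$;
\item $U_{k+1}/U_k$ is a one-dimensional subspace of $U/U_k$ generic over $K_k$.
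\end{itemize}
Let $\Lambda'\subset\PP^{m+k+1}$ be a generic $(k+2)$-plane through $o$, and $\Lambda\subset\PP^{m+k}$ its image. Then $\Lambda$ is generic, and $(o,\Lambda')$ is a generic flag over $K_{k+1}$. So the generic curve section $Y=V_k\cap\Lambda$ is the projection of the generic curve section $Y'=V_{k+1}\cap\Lambda'$ from a generic point of $\Lambda'$. Lemma (\ref{Compare}) gives $\eps_a(V_{k+1})\le\eps_a(V_k)$ for $a\le r$.

Put $Q_k=\eps_1(V_k)\cdots\eps_r(V_k)$. By Lemma (\ref{Degrees}),
\begin{equation}\label{Product}
1\le Q_k\le CD\le Ct^r.
\end{equation}
Let $u=t^{1/(2r^2)}$. The product of the $2r^3$ ratios $Q_k/Q_{k+1}$ is at most $Ct^r$, so one of them is at most $Cu$. Fix such a $k$, and write $\eps_a=\eps_a(V_k)$ and $\eps'_a=\eps_a(V_{k+1})$. Then
\begin{equation}\label{Close}
\eps'_a\le\eps_a\le Cu\,\eps'_a\qquad\mbox{for }1\le a\le r.
\end{equation}

Let $i\le r$ be the least index such that
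$$\eps_i\le At^{1/i}.$$
There is one, since otherwise $Q_k>A^rt^{\sigma_r}\ge CD$. Put $a=i-1$.

\medskip
\noindent{\em Step 2. The auxiliary variety.}
We claim that there are a variety $W\supset V_k$ of dimension $m+a$, a subvariety $\tV\subset\tW$ of dimension $m$ meeting the smooth locus, and a morphism $\psi:\tW\to\PP^N$, such that
\begin{equation}\label{Aux}
\lambda(W)\le3M\eps_i,\qquad\psi^*\cO(1)\cong L,\qquad\psi(\tV)=V.
\end{equation}

If $i=1$, take $W=V_k$ and $\tV=\tW$, and let $\psi$ be the normalization map of $V$. The curve $Y$ is a component of $Z_{\eps_1}(Y)$, so Lemma (\ref{Hilbert}) gives the bound on $\lambda(W)$.

Let $i\ge2$. Then $A<\eps_1\le Ct^r$ by (\ref{Product}), and hence $u\ge C^3$. Since $1/a-1/i\ge1/r^2$, the minimality of $i$ gives $\eps_a>At^{1/a}\ge u^2\eps_i$. Together with (\ref{Close}), this yields
$$\eps_a\ \ge\ \eps'_a\ >\ C^2\eps_{a+1}\ \ge\ C^2\eps'_{a+1}.$$
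So Proposition (\ref{Lift}) applies to both $V_k$ and $V_{k+1}$. It gives varieties $W\supset V_k$ and $W'\supset V_{k+1}$ of dimension $m+a$, defined over $K_k$ and $K_{k+1}$ respectively, with $\lambda(W)\le3M\eps_i$.

The integer $e=C\eps_{a+1}$ satisfies (\ref{Range}) for both $Y$ and $Y'$. By Lemma (\ref{Compare}),
$$\pi(W')\cap\Lambda=\pi(S_a(Y'))=S_a(Y)=W\cap\Lambda .$$
Thus $\pi(W')=W$, by (\ref{Generic}). The variety $W'$ has codimension at least two and $o$ is generic over $K_{k+1}$, so $W'\to W$ is finite and birational. Hence $\tW$ is also the normalization of $W'$, with the same line bundle $L$.

Choose a subvariety $\tV\subset\tW$ mapping onto $V_{k+1}\subset W'$. It is a component of $\nu^{-1}(V_k)$ mapping onto $V_k$. Therefore it is defined over $K_k$, and it meets the smooth locus of $\tW$ by Proposition (\ref{Lift}). Let $\rho:\tV\dashrightarrow V$ be the composite of $\tV\to V_k$ with the inverse of $V\to V_k$. Fix $x\in U_k$, defined over $K_k$ and not identically zero on $V$. Consider
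$$U^+=\bigl\{y\in U:\ \rho^*(y/x)=(s/\nu^*x)|_{\tV}\ \mbox{ for some }s\in H^0(\tW,L)\bigr\}.$$
This is a linear subspace of $U$ defined over $K_k$. The morphism $\tW\to W'$ shows that it contains $U_{k+1}$. Since $U_{k+1}/U_k$ is generic over $K_k$, we conclude that $U^+=U$.

We can therefore choose a linear map $U\to H^0(\tW,L)$, $y\mapsto s$, as in the definition of $U^+$, which agrees with $\nu^*$ on $U_k$. Its image has no base points. It defines a morphism $\psi:\tW\to\PP^N$ which restricts to $\rho$ on $\tV$. This proves the claim.

\medskip
\noindent{\em Step 3. The curves.}
By (\ref{Aux}), the choice of $i$, and (\ref{Large}),
$$(6\lambda(W)+1)^i+i\ \le\ (19MA)^i\,t+i\ \le\ (20MA)^r\,t\ \le\ \dim W .$$
Let $v\in\tV$ be a smooth point of both $\tV$ and $\tW$. By Theorem (\ref{Planes}) there is a linear morphism $\varphi:\PP^i\to\tW$ with $\varphi(p)=v$ for some $p$. Near $v$, the variety $\tV$ is defined by $i-1$ equations. Hence $\varphi^{-1}(\tV)$ contains a curve through $p$. The composite $\psi\circ\varphi$ pulls $\cO(1)$ back to $\cO(1)$, so it embeds $\PP^i$ as an $i$-plane of $\PP^N$. This plane contains a curve of $V$ through $\psi(v)$.

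The points $\psi(v)$ are dense in $V$. By semicontinuity of fiber dimension, the pairs $(z,\Pi)$, where $\Pi$ is an $r$-plane through $z\in V$ and $\dim_z(V\cap\Pi)\ge1$, form a closed set. Its image in $V$ is closed and dense, so it is all of $V$.\qed

\section{Twisted varieties}\label{Twisted}

For $1\le k<n$, let $\tau_d(n,k)$ be the least degree of a $d$-twisted closed set of codimension $k$ in $\PP^n$, irreducible or not. The following answers the question of Lim, Nie, and Zeng.

\begin{corollary}\label{Answer}
For all $d\ge1$ and $1\le k<n$ we have $\tau_d(n,k)>c_k(n-k)^{\sigma_k}$. Consequently, for fixed $d$ and $k$,
$$\tau_d(n,k)=\Theta\bigl(n^{1+\frac12+\cdots+\frac1k}\bigr)\qquad\mbox{as }n\to\infty.$$
\end{corollary}
\proof A component of dimension $n-k$ of a $d$-twisted set contains no curve lying in a $k$-plane. So the lower bound follows from Theorem (\ref{Main}) with $r=k$. The upper bound is \cite[Theorem 1.2]{LNZ}, which provides a $d$-twisted complete intersection of codimension $k$ and degree at most $c_{d,k}\,n^{\sigma_k}$, with $c_{d,k}$ depending only on $d$ and $k$.\qed

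\begin{remark}
The same complete intersections show that the exponent in Theorem (\ref{Main}) is optimal. We make no claim about the best constant. The curves in that theorem pass through any prescribed point, so the lower bound holds as soon as a dense open subset of $V$ meets every $k$-plane in a finite set. In particular it applies to the affine varieties of \cite{DL} and \cite{DKL}.
\end{remark}

The explicit dependence of $c_r$ on $r$ allows the codimension to grow with $n$. Put $\ell=\log n$ and
$$\Phi(n,k)=\begin{cases}\ell\,\log(k+1)&\mbox{if }k\le\ell,\\[2pt] k\,\log\bigl(2+\ell/\log k\bigr)&\mbox{if }k>\ell.\end{cases}$$

\begin{theorem}\label{Uniform}
There are absolute constants $\alpha,\beta>0$ such that, for all sufficiently large $n$ and all $1\le k\le n/2$,
$$\alpha\,\Phi(n,k)\le\log\tau_1(n,k)\le\beta\,\Phi(n,k).$$
The upper bound is achieved by a complete intersection.
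\end{theorem}
\proof For the upper bound we use the dimension count of \cite[\S3]{LNZ}. Let $d_i$ be the least positive integer with $\binom{d_i+i}{i}>n^2$. Cut a fixed $k$-plane successively by hypersurfaces of degrees $d_k,\ldots,d_1$. At the first step where the dimension fails to drop, the hypersurface of degree $d_i$ contains an $i$-dimensional component of the previous intersection. This component has a finite projection onto $\PP^i$, so containing it imposes at least $\binom{d_i+i}{i}>n^2$ conditions. The Grassmannian of $k$-planes has dimension at most $n^2$. Hence a general complete intersection of type $(d_1,\ldots,d_k)$ is $1$-twisted.

We estimate $\Sigma=\sum_{i\le k}\log d_i$. The $d_i$ are nonincreasing, $d_1=n^2$, and $d_i\le2i\,n^{2/i}$. There are three ranges.
\begin{itemize}
\item If $k\le\ell$, then $\Sigma\le2\ell\sigma_k+k\log(2k)=O(\Phi)$.
\item If $\ell<k\le\ell^6$, then $d_i=O(\ell)$ for $i>\ell$. So $\Sigma=O(k\log\ell)=O(\Phi)$.
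\item If $k>\ell^6$, the terms with $i\le\sqrt k$ contribute at most $2\ell\sqrt k\le k$. For $i>\sqrt k$, the integer $d=\lceil8\ell/\log k\rceil$ satisfies $d\le\sqrt i$, so that $\binom{d+i}{d}>(i/d)^d\ge k^{d/4}\ge n^2$. Thus $d_i\le d$, and again $\Sigma=O(\Phi)$.
\end{itemize}

For the lower bound, let $V$ be a $1$-twisted variety of dimension $m=n-k\ge n/2$. Suppose first that $k\le\ell$, and take $r=\lfloor k^{1/24}\rfloor$. Theorem (\ref{Main}) gives
$$\log\deg V\ge\sigma_r\log(n/2)-\gamma\sqrt\ell.$$
This is the required bound, because $\sigma_r\ge\max\{1,\frac1{24}\log k\}$.

Now let $k>\ell$, and put $d=\max\{2,\lfloor\ell/(3\log k)\rfloor\}$. At a smooth point of $V$, choose affine coordinates $(z,y)\in\Af^m\times\Af^k$ in which $V$ is formally the graph $y=f(z)$ of $k$ power series of order at least two. We claim that there are linearly independent $v_1,\ldots,v_k\in\FF^m$ such that the $k$ series $f(u_1v_1+\cdots+u_kv_k)$ have order at least $d$.

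For $d=2$ any independent vectors will do. For $d\ge3$ choose them in turn. Given $v_1,\ldots,v_{i-1}$, we must kill the coefficients of those monomials of degree less than $d$ in $u_1,\ldots,u_i$ which involve $u_i$. This imposes at most $k^{d+1}\le n^{2/3}$ homogeneous equations of positive degree on $v_i$. Their solution set has dimension at least $m-n^{2/3}\ge k$. So it is not contained in the span of the earlier vectors, and the claim follows.

The $k$-plane spanned by the $v_i$ meets $V$ in a finite set, because $V$ is $1$-twisted. The intersection multiplicity at the origin is the colength of an ideal of $\FF[[u_1,\ldots,u_k]]$ generated by $k$ series of order at least $d$. It is therefore at least $d^k$, and B\'ezout's theorem gives $\deg V\ge d^k$. Finally $2+\ell/\log k\le3d+5\le d^4$, so $\log\deg V\ge\Phi(n,k)/4$.\qed

\end{document}
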